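\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\WW}{\mathcal W}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\bn}{\mathbf n}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\begin{document}
\title{Small prime factors force product formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A P-recursive integer sequence of at most exponential growth is shown to have
a product formula if and only if the prime factors of its $n$th term are
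$O(n)$. This applies to the number of standard Young tableaux in every linear
family of skew, shifted or truncated shapes with a fixed number of rows. The
method also shows that $n!+1$ has a prime factor larger than $cn\log n$ for a
positive proportion of all $n$.
\end{abstract}

\maketitle

\section{Introduction}

When the terms of a combinatorial sequence have only small prime factors, one
expects a product formula. This is how Adin, King and Roichman~\cite{AKR} found
their formulas for standard Young tableaux (SYT) of truncated shapes. Large
prime factors serve, conversely, as evidence that there is no
formula~\cite{AKR,Pa}. The closing question of~\cite{AKR} asks for the shapes
whose number of SYT has no prime factor exceeding the size, and for product
formulas for all these shapes. It is not clear in advance that such formulas
must exist.

We prove that they must, for a large class of sequences. \emph{An integer
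sequence which satisfies a linear recurrence with polynomial coefficients, and
grows at most exponentially, has a product formula if and only if all prime
factors of its $n$th term are $O(n)$.} The class contains all binomial sums. It
also contains the number of SYT in any family of shapes with a fixed number of
rows whose ends move linearly with $n$.

The main step needs no growth condition. It shows that if the recurrence has a
singularity that cannot be removed, then the $n$th term has a prime factor
larger than $cn\log n$ for a positive proportion of all $n$. This applies to
$n!+1$.

\smallskip

Write $P^+(a)$ for the largest prime factor of $a$. Erd\H os and
Stewart~\cite{ES} proved that $\limsup P^+(n!+1)/n>2$. The bound was raised to
$5/2$ by Luca and Shparlinski~\cite{LS}, to $11/2$ by Stewart~\cite{St1}, and to
$1+9\log2$ by Lai~\cite{La}. The order $n\log n$ was known under the $abc$
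conjecture~\cite{MW}. Sequences involving only finitely many primes were
described by P\'olya~\cite{Po} for constant coefficients, and by
B\'ezivin~\cite{Be} for polynomial coefficients. Lower bounds for the number of
prime divisors are due to Shparlinski~\cite{Sh} for constant coefficients, and
to Luca~\cite{Lu} for polynomial coefficients in order two. For constant
coefficients in order two, superlinear bounds on $P^+$ are known~\cite{St2}.

\smallskip

Section~\ref{sec:basic} collects definitions and known results.
Section~\ref{sec:orbits} bounds the zeros and the heights of solutions of a
recurrence. Recurrences with an essential singularity are treated in
Section~\ref{sec:sing}, whose main result is Theorem~\ref{t.sing}. The other
recurrences are treated in Section~\ref{sec:nonsing}, which ends with the
characterization of product formulas, Theorem~\ref{t.main}.
Section~\ref{sec:syt} applies it to tableaux, and Section~\ref{sec:final} lists
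what remains open.

\section{Preliminaries and Basic Concepts}\label{sec:basic}

Identities between sequences are meant for all large $n$. A sequence is
\emph{P-recursive} if it satisfies a nontrivial linear recurrence with
polynomial coefficients, and \emph{hypergeometric} if $a_{n+1}/a_n$ is a
rational function of $n$. Its \emph{$T$-sections} are the sequences
$(a_{Tn+r})_n$, $0\le r<T$. It has a \emph{product formula} if, for some $T$,
every $T$-section is of the form
$$
c\,\rho^n\,\frac{\prod_i\Gamma(n+\alpha_i)}{\prod_j\Gamma(n+\beta_j)}
\qquad(\rho,\alpha_i,\beta_j\in\Q),
$$
with finite products and a real constant $c$, possibly zero. We put
$P^+(0)=P^+(\pm1)=1$.

\medskip

Let $F$ be a sufficiently large Galois number field, and $V=F^d$. A
\emph{presentation} of $(a_n)$ consists of a connected algebraic group
$G\subseteq GL(V)$, a matrix $A\in G(F(x))$, a row vector $\ell$ over $F(x)$, and
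vectors $y_n\in V$ with
$$
y_{n+1}=A(n)y_n,\qquad a_n=\ell(n)y_n\qquad(n\ge n_0).
$$
Put $\sigma(x,g)=(x+1,A(x)g)$. An irreducible subvariety of $\A^1\times G$ is
\emph{horizontal} if $x$ is not constant on it. The presentation is
\emph{reduced} if:
\begin{itemize}
\item[(R1)] no proper horizontal subvariety is mapped into itself by a positive
power of $\sigma$;
\item[(R2)] the orbit $Gy_{n_0}$ spans $V$;
\item[(R3)] if $\ell(x)gy$ vanishes identically on $\A^1\times G$, then $y=0$.
\end{itemize}

\begin{proposition}\label{p.galois}{\rm (Galois Reduction)}
For every P-recursive sequence of rational numbers there is $T$ such that each
$T$-section is zero or has a reduced presentation.
\end{proposition}

\begin{proof}
By \cite[Chapter~1, in particular 1.16, 1.20 and 1.21]{PS}, for some $T$ the
companion system with step $T$ has a connected Galois group $G$, and a rational
change of basis puts its matrix in $G(\overline\Q(x))$. The Picard--Vessiot ring
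is then $\overline\Q(x)[G]$. It is a simple difference ring, which gives (R1). To
get (R2) and (R3), pass to a subquotient of $V$ and to the image of $G$; this
preserves (R1).
\end{proof}

The \emph{transfer matrices} are $M_{n,n'}=A(n'-1)\cdots A(n)$ for $n\le n'$, and
$M_{n',n}=M_{n,n'}^{-1}$.

Choose an integer $\tau$ and finitely many $\xi\in F$, distinct modulo $\Z$, so
that every pole of $A^{\pm1}$ is of the form $\xi+j$ with $0\le j<\tau$. These
$\xi$ are the \emph{singularities}. Put
$$
B(x)=A(x+\tau-1)\cdots A(x).
$$
Call $\xi$ \emph{essential} if the image of $B$ in $PGL(V)$ is not regular at
$\xi$; compare the valuation growths of van Hoeij~\cite{vH}.

Let $N_\xi$ be the smallest closed normal subgroup $N$ of $G$ such that the image
of $B$ in $G/N$ is regular at $\xi$. It exists because $G/(N\cap N')$ is a closed
subgroup of $G/N\times G/N'$. It is connected because $G/N^0\to G/N$ is finite.
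Thus $\xi$ is essential exactly when $N_\xi$ contains a non-scalar matrix.

\begin{lemma}\label{l.gauge}
If $A\in GL_d(F(x))$ has no essential singularity, then
$$
A(x)=r(x)\,S(x+1)\tilde A(x)S(x)^{-1}
$$
with $r\in F(x)$, a polynomial matrix $S$, and $\tilde A\in GL_d(F[x])$.
\end{lemma}

\begin{proof}
Divide $A$ by a product of powers of the $x-\xi$, so that $B$ becomes regular and
invertible at each $\xi$. Take the standard lattice over the local ring at $\xi$,
and transport it by $A$ to $\xi+1,\xi+2,\ldots$. From $\xi+\tau$ on it is
standard again. At all other points take the standard lattice. These lattices are
the localizations of a free module $S(x)F[x]^d$, and $S(x+1)^{-1}A(x)S(x)$ is
regular and invertible everywhere. A scalar denominator of $S$ can be absorbed in
$r$.
\end{proof}

The absolute values $|\cdot|_v$ of $F$ are normalized so that the product formula
holds and $h([z])=\sum_v\log\|z\|_v$ is the absolute logarithmic height, where
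$\|z\|_v=\max_i|z_i|_v$. For a vector, matrix or polynomial $z$ put
$h(z)=h([1:z])$. The height of a subspace is that of its Pl\"ucker point. The
prime below a finite place $v$ is $p_v$. An object of height $\eta$ is
non-integral at only $O(\eta)$ finite places.

Throughout, $X$ is large and $\LL=\log X$. The letter $C$ denotes constants, not
always the same, which depend only on the fixed data. We use the entries of $g$
and $g^{-1}$ as coordinates on $G$. For $n_0\le n,n'\le3X$ and large $p_v$,
\begin{equation}\label{e.M}
h(M_{n,n'})\ll|n-n'|\LL,\qquad
\log\|M_{n,n'}\|_v\ll\Big(\frac{|n-n'|}{p_v}+1\Big)\LL .
\end{equation}

A polynomial over $F$ has \emph{type} $(D,\eta)$, where $D\ge2$ and $\eta\ge1$,
if its degree is at most $D$ and its height at most $\eta$. A closed set has type
$(D,\eta)$ if it is the set of common zeros, over $\overline\Q$, of such
polynomials.

\begin{proposition}\label{p.elim}{\rm (Effective Elimination)}
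Let the number of variables be bounded.
\begin{itemize}
\item[(i)] Apply to sets of type $(D,\eta)$ a bounded number of Boolean
operations, products, projections and Zariski closures. If the result is closed,
then it has type $(D^C,D^C\eta)$, and so does each of its $F$-irreducible
components. If it is a linear space, its height is at most $D^C\eta$.
\item[(ii)] If $\Phi,\Phi_1,\Phi_2,\ldots$ have type $(D,\eta)$ and $\Phi$
vanishes at the common zeros of the $\Phi_i$, then $\Phi^\mu=\sum_i\Psi_i\Phi_i$,
with $\mu\le D^C$ and $\Psi_i$ of type $(D^C,D^C\eta)$.
\end{itemize}
\end{proposition}

Part (i) combines elimination of quantifiers by determinants~\cite{He,BPR} with
the arithmetic B\'ezout inequality for Chow forms~\cite{BGS,KPS}. Part (ii) is
the arithmetic Nullstellensatz~\cite{KPS}, with the Rabinowitsch trick. What
matters is that the bounds are polynomial in $D$ and linear in $\eta$. Conditions
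on dimension are covered by (i), since a closed set has dimension at least $r$
exactly when some linear map sends it onto $\A^r$. Projective spaces are handled
in affine charts.

\section{Zeros and Heights Along Orbits}\label{sec:orbits}

In this section a reduced presentation is fixed. Intervals consist of integers
$\ge n_0$.

\begin{lemma}\label{l.zero}
There is $C$ with the following property. Let $K\ge2$, $L\ge1$, and let $I$ be an
interval with $|I|\ge K^CL$. Let $g_n\in G$ satisfy $g_{n+1}=A(n)g_n$. If a
polynomial $\Phi$ has degree at most $L$ in $x$ and at most $K$ in $g$, and is
not identically zero on $\A^1\times G$, then $\Phi(n,g_n)=0$ for fewer than
$|I|/K$ values $n\in I$.
\end{lemma}

\begin{proof}
Take closures in a product $\PP^1\times\PP^m$, with hyperplane classes $H_x$ and
$H_g$. For a horizontal $\Omega$ of dimension $r+1$ put
$\alpha=\Omega\cdot H_xH_g^r$ and $\beta=\Omega\cdot H_g^{r+1}$. By its Chow form,
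the generic fibre of $\Omega$ is cut out by polynomials of degree at most $\beta$
in $x$ and $\alpha$ in $g$.

Suppose that $\alpha\le K^C$ and $\beta\le K^CL$. Suppose also that a polynomial
of degrees at most $K^CL$ in $x$ and $K^C$ in $g$ is not zero on $\Omega$, but
vanishes at $|I|/K^C$ points $(n,g_n)\in\Omega$. If the lemma fails, this holds
for $\Omega=\A^1\times G$.

By B\'ezout's theorem the intersection has at most $K^CL$ vertical components,
each containing at most one of the points. It has at most $K^C$ horizontal
components, whose invariants satisfy bounds of the same form as those of
$\Omega$. If $|I|/L$ exceeds a large power of $K$, one horizontal component
$\Omega'$ contains $|I|/K^C$ of the points.

For some $1\le j\le K^C$ there are then $|I|/K^C$ values $n$ such that the points
with indices $n$ and $n+j$ both lie on $\Omega'$. By (R1), some equation of
$\Omega'$, composed with $\sigma^j$, is not zero on $\Omega'$. Clearing
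denominators puts us in the original situation, with $\Omega'$ in place of
$\Omega$. The dimension has dropped, and this cannot be repeated more than
$\dim G$ times.
\end{proof}

Call $n_1,\ldots,n_d$ \emph{independent} if the forms $\ell(n_i)M_{n_0,n_i}$ are
linearly independent.

\begin{corollary}\label{c.indep}
There is $\theta_1>0$ such that, for large $H$, any $H^{1-\theta_1}$ integers in
an interval of length $H$ include $d$ independent ones. Moreover, $y_n$ is
obtained from $a_n,\ldots,a_{n+C}$ by a fixed matrix of rational functions of
$n$.
\end{corollary}

\begin{proof}
If the forms have a common zero $y\ne0$, apply Lemma~\ref{l.zero} to the
numerator of $\ell(x)gy$, which is nonzero by (R3). One independent tuple
$(n+j_i)$ shows that the matrix with rows $\ell(x+j_i)A(x+j_i-1)\cdots A(x)$ is
invertible over $F(x)$.
\end{proof}

The next lemma says that an orbit cannot keep a small height for long. Its proof
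uses interpolation determinants, as in \cite{BP,HB}. The first case uses the
$p$-adic interpolation of~\cite{BBY}. The second resembles arguments for
congruence-preserving sequences~\cite{PZ}.

\begin{lemma}\label{l.height}
For each representation $U$ of $G$ over $F$ there is $C$ with the following
property. Let $K\ge\LL$, let $I\subseteq[X,2X]$ be an interval, and suppose
$\eta:=|I|/K^C\ge1$. Let $\omega_n$ be $F$-points of $\PP(U)$ with
$\omega_{n+1}=A(n)\omega_n$. If $h(\omega_n)\le\eta$ for at least $|I|/K$ values
$n\in I$, then $\omega_n$ is fixed by $G$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the set of these $n$, and let $\omega=\omega_n$ for one of
them. Suppose that $Z=\overline{G\omega}$ has dimension $r\ge1$. It has type
$(O(1),O(\eta))$. Put $J=\lceil K^{20}\rceil$ and $L=\lceil J\eta\rceil$. Taking
$C$ large, we make $|I|/L$ exceed any fixed power of $J$.

Choose $\binom{J+r}{r}$ monomials $m_j$ of degree $J$ which are linearly
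independent on $Z$, and put $R=L\binom{J+r}{r}$. To each $n$ attach the row
$\big(n^im_j(\omega_n)\big)_{0\le i<L,\;j}$. By Lemma~\ref{l.zero}, any $|I|/J$
elements of $\mathcal E$ include $R$ whose rows have a determinant $\Delta\ne0$.
Put
$$
\gamma_v=\log\Big(\prod_n\|\omega_n\|_v^J\Big/|\Delta|_v\Big),
$$
the product being over these $R$ elements. Then $\gamma_v\ge0$ at finite places,
$\gamma_v\ge-O(RL\LL)$ at infinite ones, and $\sum_v\gamma_v\le RJ\eta$. Hence
\begin{equation}\label{e.det}
\sum_{v\text{ finite}}\gamma_v\ll RL\LL .
\end{equation}

\smallskip\noindent\emph{Case 1: every $N_\xi$ fixes $\omega$.}
Then $\omega$ lies in one of the finitely many common eigenspaces of the groups
$N_\xi$. This space is $G$-stable, since $G$ is connected, and on it $A$ has no
essential singularity. By Lemma~\ref{l.gauge} we may write
$\omega_n=S(n)\tilde\omega_n$, with $\tilde\omega_{n+1}=\tilde A(n)\tilde\omega_n$.
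Fix a place $v$ with $F_v=\Q_p$ at which $S$ and $\tilde A^{\pm1}$ are integral,
and scale so that $\|\tilde\omega_n\|_v=1$.

Modulo $p$ the matrices $\tilde A(n)$ are periodic. So there is a constant
multiple $\pi$ of $p^2$ such that any $\pi$ consecutive ones have product
$\equiv1$. Choose the $R$ rows in one residue class $n_1$ modulo $\pi$. In the
coordinates $((n-n_1)/p,\tilde\omega_n)$, advancing $n$ by $\pi$ is a polynomial
map over $\Z_p$ congruent to the identity. Along the class, the $j$th difference
of every column is therefore divisible by $p^j$. Newton's expansion and the
Cauchy--Binet formula give $p^{\binom R2}\mid\Delta$. Since
$\log\|\omega_n\|_v\ge-O(\LL)$, inequality \eqref{e.det} gives $R\ll L\LL$. But
$R\ge LJ$.

\smallskip\noindent\emph{Case 2: some $N_\xi$ moves $\omega$.}
Replace $U$ by the span of $Z$, using a subset of the old coordinates. This does
not increase heights, and the new representation has coefficients of height
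$O(\eta)$. On this space $B(x)$ is a power of $x-\xi$ times a matrix $B_0(x)$,
with $B_0(\xi)$ nonzero and singular. Let $\phi_-$ be a nonzero row of
$B_0(\xi)$. Let $\phi_+$ be a nonzero form of height $O(\eta)$ with
$\phi_+B_0(\xi)=0$. The sets $Z_\pm=Z\cap\{\phi_\pm=0\}$ have dimension $r-1$.

Put $P=LJ^{1/2}$, and take one place above each completely split prime in
$[P,2P]$. We discard three kinds of places.
\begin{itemize}
\item Those at which the coefficients above are not integral. There are
$O(\eta)$.
\item Those modulo which the equations of $Z_\pm$ define a set of dimension at
least $r$. There are $O(\eta)$: the set $Z_\pm$ misses a linear space of
codimension $r$ and bounded height, and Proposition~\ref{p.elim}(ii) applies.
\item Those at which $\xi-\xi'\equiv j$ for another singularity $\xi'$ and some
$|j|\le2P/K^2$. There are $O(1)$ for each $j$.
\end{itemize}
A set $\mathcal P$ of $\gg P/\LL$ places remains.

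Let $v\in\mathcal P$ and let $m\equiv\xi\pmod v$ be an integer; bars denote
reduction modulo $v$. If $B_0(\xi)\bar\omega_m=0$, then $\bar\omega_m\in\bar Z_-$,
and we say that $v$ \emph{constrains} the integers in $[m-P/K^2,m]$. Otherwise
$\bar\omega_{m+\tau}\in\bar Z_+$, and $v$ constrains the integers in
$[m+\tau,m+P/K^2]$. If $v$ constrains $n$, then $\bar\omega_n$ lies in a linear
image of $\bar Z_\pm$ which depends only on $n$ modulo $p_v$. So the rows
constrained by $v$ have rank $O(PJ^{r-1})=O(RJ^{-1/2})$ modulo $v$, and
\begin{equation}\label{e.rank}
\gamma_v\gg\#\{\text{rows constrained by }v\}-O(RJ^{-1/2}).
\end{equation}

It remains to find many constrained rows. Cut $I$ into blocks of length
$b=\lfloor P/K^4\rfloor$. Call a block heavy if it has $b/2K$ elements of
$\mathcal E$. There are $\gg|I|/Kb$ heavy blocks. Hence there are $\gg|I|/Kb$
disjoint triples of heavy blocks, each of diameter $O(Kb)$. If the middle block
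of a triple contains an integer $\equiv\xi\pmod v$, then $v$ constrains
$\gg b/K$ elements of $\mathcal E$ in one of the outer blocks.

Put $\beta=b/8P$, and let $\psi$ be the $1$-periodic function equal to
$\max(0,1-|t|/\beta)$ for $|t|\le1/2$. Its mean is $\beta$, and its Fourier
coefficients are nonnegative with sum $1$. With integers $\xi_v\equiv\xi\pmod v$,
put
$$
\Psi(t)=\sum_{v\in\mathcal P}\psi\big((t-\xi_v)/p_v\big).
$$
For $j\ne0$, the mean square of $\sum_ve^{2\pi ij(t-\xi_v)/p_v}$ over the real
interval spanned by $I$ is
$$
\ll P+\sum_{v\ne v'}\frac{P^2}{|I|\,|p_v-p_{v'}|}
\ll P+\frac{P^3\LL}{|I|}\ll\frac{P^2}{J}.
$$
By Minkowski's inequality the same bound holds for $\Psi-\beta|\mathcal P|$.
Since $\beta|\mathcal P|\gg P/K^5$, we have $\Psi\ge\beta|\mathcal P|/2$ outside a
set of measure $O(|I|/K^{10})$. Most middle blocks have such a point in their
central half, and so contain an integer $\equiv\xi$ for $\gg\beta|\mathcal P|$
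places.

The number of constrained pairs in $\mathcal E\times\mathcal P$ is therefore
$\gg|I||\mathcal P|/K^6$. Hence $\gg|I|/K^6$ elements of $\mathcal E$ are each
constrained by $\gg|\mathcal P|/K^6$ places. Choose the $R$ rows among these.
Summing \eqref{e.rank} gives $\sum_{v\in\mathcal P}\gamma_v\gg R|\mathcal P|/K^6\gg RLK^3$,
contrary to \eqref{e.det}.
\end{proof}

By passing to exterior powers, Lemma~\ref{l.height} applies to subspaces as well
as to points.

\begin{corollary}\label{c.form}
There is $C$ such that, for all but $X/\LL$ integers $n\in[X,2X]$, no nonzero
linear form over $F$ of height at most $X/\LL^C$ vanishes at $y_n$.
\end{corollary}

\begin{proof}
Put $\eta_i=X/\LL^{(d-i)C'}$ for $0\le i\le d$, with $C'$ large. Let $U_n^i$ be
the span of the forms of height at most $\eta_i$ that vanish at $y_n$. Suppose
$U_n^0\ne0$ for $X/\LL$ values of $n$. Then for some $i$ we have
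$0\ne U_n^i=U_n^{i+1}$ for $\gg X/\LL$ values. These have density $\gg1/\LL$ in
some interval of length about $\eta_{i+1}/\LL^2$.

For two of them, $n$ and $n'$, in this interval, \eqref{e.M} gives
$U_n^iM_{n',n}\subseteq U_{n'}^{i+1}=U_{n'}^i$. By symmetry equality holds. These
subspaces have height $O(\eta_i)$, so they are $G$-stable by
Lemma~\ref{l.height}. This contradicts (R2).
\end{proof}

\section{Recurrences with an Essential Singularity}\label{sec:sing}

In this section $(a_n)$ is an integer sequence with a reduced presentation that
has an essential singularity. Fix one, $\xi$, irrational if possible, and put
$N=N_\xi$.

If few primes are available, each must divide many terms to a high power. In
\cite{LS,St1,La} these powers are estimated one prime at a time. Here many primes
are treated together. Each forces certain transfer matrices to be close to a
subvariety of codimension two. Some polynomial of degree about $\sqrt s$ vanishes
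on $s$ such subvarieties, and by the product formula it must then vanish at the
transfer matrices. The singularity is used to exclude this.

\medskip

Choose $\nu_1=1,\nu_2,\ldots,\nu_e$ in the linear span of $N$ so that the rows
$\ell(x)\nu_j$ are a basis of the span of $\ell(x)N$. Let $b(x)$ be the matrix
with these rows. For large $n$ it has rank $e$, and
\begin{equation}\label{e.b}
b(n)y=0\iff\ell(n)Ny=0.
\end{equation}
We have $e\ge2$. Otherwise all $\ell(n)$ lie in one eigenspace of $N$. This space
is $G$-stable, so it is all of $V^*$ by (R3), and $N$ is scalar.

The vector $b_n=b(n)y_n$ has first entry $a_n$. For $n\in[X,2X]$ with $a_n\ne0$
define the \emph{weights}
$$
\la_v(n)=\log\big(\|b_n\|_v/|a_n|_v\big)\ge0 .
$$

\begin{lemma}\label{l.weights}\
\begin{itemize}
\item[(i)] Always $\sum_v\la_v(n)\ll X\LL$. For all but $X/\LL$ integers
$n\in[X,2X]$ we have $a_n\ne0$ and $\sum_v\la_v(n)\ge X/\LL^C$.
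\item[(ii)] The finite places not dividing $a_n$ contribute $O(\LL)$ to this sum.
\item[(iii)] If $n_1,\ldots,n_d$ are independent and lie in an interval of length
$H$, then $\sum_v\min_i\la_v(n_i)\ll H\LL$.
\end{itemize}
\end{lemma}

\begin{proof}
The sum in (i) is $h([b_n])$. Some nonzero combination of $\ell(n)$ and
$\ell(n)\nu_2$, of height at most $h([b_n])+O(\LL)$, vanishes at $y_n$; if $a_n=0$
then $\ell(n)$ does. So (i) follows from \eqref{e.M} and Corollary~\ref{c.form}.
Part (ii) follows from the last assertion of Corollary~\ref{c.indep}, since the
terms are integers. For (iii), each $b_{n_i}$ is obtained from
$(a_{n_1},\ldots,a_{n_d})$ by a matrix of height $O(H\LL)$.
\end{proof}

Given $\la>0$, put $T_v=\{n:\la_v(n)\ge\la\}$. By (iii) and
Corollary~\ref{c.indep}, every sufficiently long interval $I$ satisfies
\begin{equation}\label{e.sparse}
|T_v\cap I|\le|I|^{1-\theta_1}\qquad\text{if }|I|\le\la/\LL^2 .
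\end{equation}

Call $m\in[X,2X]$ \emph{$Q$-marked} if there is a place $v(m)$, above a prime
$\ge X^{3/4}$, with the following property. Among the pairs $(m',\xi')$ with
$\xi'$ essential and $m'$ an integer within $3Q$ of $m$, the congruence
$m'\equiv\xi'\pmod{v(m)}$ holds for $(m,\xi)$ and for no other pair.

\begin{lemma}\label{l.marked}
There are $\ep_0,c_1>0$ and, for large $X$, a set $\GG$ of at least $c_1X$
integers in a subinterval of $[X,2X]$ of length $\ep_0X/2$, with the following
property. If $Q\le\ep_0X$ and $t\ge Q^{0.99}$, then any $t$ elements of $\GG$ span
an interval containing at least $t/\LL^2$ integers that are $Q$-marked.
\end{lemma}

\begin{proof}
Let $f\in\Z[x]$ be the minimal polynomial of $\xi$. By Chebyshev's
argument~\cite{Na}, for $Y\le X$ the primes up to $Y$ contribute $X\log Y+O(X)$ to
$$
\sum_{m\in[X,2X]}\log|f(m)|=(\deg f)X\LL+O(X).
$$

If $\xi$ is irrational, then $\gg X$ integers $m$ satisfy $m\equiv\xi$ at a place
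with $p_v>X$. If this place does not mark $m$ for $Q=\ep_0X$, it divides one of
$O(\ep_0X)$ nonzero numbers $j+\xi-\xi'$. There are $O(\ep_0X)$ such places, and
each spoils at most one $m$. For small $\ep_0$ we get $\gg X$ integers that are
$Q$-marked for all $Q\le\ep_0X$.

Otherwise all essential singularities are rational, and a prime $p\ge X^{3/4}$
dividing $f(m)$ marks $m$ as soon as $p>CQ$. Take the $\gg X$ integers $m$ for
which there is such a prime. They are $Q$-marked for $Q\le X^{0.7}$. For larger
$Q$ we have $t\ge X^{0.69}$. By the prime number theorem for progressions in short
intervals~\cite[Ch.~IX]{Pr}, an interval of length $t$ contains $\gg t/\LL$
integers with $f(m)$ prime. These are $Q$-marked if $\ep_0$ is small.

In both cases, restrict the $\gg X$ integers to a suitable subinterval.
\end{proof}

The hypersurface $\ell(x)gy_{n_0}=0$ has finitely many horizontal components. By
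(R1), at most one power of $\sigma$ maps a given component to another. So there
is $j_0$ such that, for $j>j_0$ and all but finitely many $x$, the set
$$
\mathcal Y_x^j=\{g\in G:\ \ell(x)gy_{n_0}=\ell(x+j)A(x+j-1)\cdots A(x)gy_{n_0}=0\}
$$
has codimension at least two.

A \emph{pattern} is a pair $(v,\bn)$, where $\bn=(n_1<\cdots<n_k)$ has all its
entries in $T_v\cap\GG$. Its \emph{gaps} are the numbers $n_{i+1}-n_i$. The next
lemma is the main step of the paper.

\begin{lemma}\label{l.main}
For every $\theta>0$ there is $\ep\in(0,1)$ such that, for any fixed $\delta>0$
and large $X$, the following is impossible.

We have $X^\delta\le Q\le\ep_0X$ and $\Lambda=Q^\ep$. A nonempty family $\FF$ of
patterns satisfies $p_v\ge X^\theta$ and $n_k-n_1\le Q$, and no integer occurs in
more than $\Lambda|\FF|/X$ of them. One of the following holds.
\begin{itemize}
\item[(a)] $k=d+1$, $\la\ge Q/\Lambda$, and all gaps are at least $Q/\Lambda$.
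\item[(b)] $k=2$, $\la\ge X/\Lambda$, and all gaps are at least $Q/\Lambda$.
\item[(c)] $k=2$, $\la\ge X/\Lambda$, and all gaps equal one number $j$ with
$j_0<j\le\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
Scalars play no role here, so we replace $G$, $N$ and the transfer matrices by
their images in $PGL(V)$, with coordinates from the adjoint representation. We
choose first a large constant $\Theta$, and then a small $\ep$. The constants $C$
depend on neither.

In case (a) put
$$
\WW=\{1\}\times G^d,\qquad w(\bn)=(M_{n_1,n_i})_i,\qquad
(g\cdot u)_i=g_iu_ig_1^{-1}\quad(g\in G^k).
$$
In cases (b) and (c) put
$$
\WW=G^2,\qquad w(\bn)=(M_{n_0,n_i})_i,\qquad(g\cdot u)_i=g_iu_i .
$$
In all cases $w(\bn')=g(\bn,\bn')\cdot w(\bn)$, where
$g(\bn,\bn')=(M_{n_i,n_i'})_i$. By \eqref{e.M}, for $p_v\ge X^\theta$,
\begin{equation}\label{e.w}
Q\le\la\Lambda,\qquad h(w(\bn))\le\la\Lambda^2,\qquad
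\log\|w(\bn)\|_v\le\Lambda^2(\la X^{-\theta}+1).
\end{equation}

\smallskip\noindent\emph{Step 1: a variety through each point.}
Let $R=\dim\WW$. For $0\le i\le R+1$ put $D_i=\Lambda^{\Theta^i}$ and
$E_i=\Lambda^{\Theta^{2R+4-i}}$. Consider the least dimension of a closed subset
of $\WW$ of type $(D_i,Q/E_i)$ containing $w(\bn)$. It is non-increasing in $i$.
So there is an $i$ for which it is the same at levels $i$ and $i+1$, for a
proportion $1/(R+1)$ of the patterns. Keep only these, and put
$$
D=D_i,\qquad E=E_{i+1}\ge D^\Theta,\qquad q=Q/E^\Theta .
$$
Call an object \emph{small} if it has type $(D^C,D^Cq)$.

Let $W(\bn)$ be an $F$-irreducible component, through $w(\bn)$, of a minimizing
set at level $i$. It is small. Moreover,
\begin{equation}\label{e.W}
\text{a closed set of type }(D^\Theta,Q/E)\text{ that contains }w(\bn)
\text{ contains }W(\bn),
\end{equation}
since otherwise its intersection with $W(\bn)$ would lower the dimension at level
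$i+1$.

Cut $[X,2X]^k$ into cubes of side about $Q/E^2$. The patterns meet $O(E^{2k}X/Q)$
cubes. Let $\FF_1$ be the set of patterns in a fullest cube. Each coordinate takes
at least $Q/E^{2k+1}$ values on $\FF_1$. For $\bn,\bn'$ in $\FF_1$, the set
$g(\bn,\bn')W(\bn)$ has type $(D^\Theta,Q/E)$. By \eqref{e.W} and symmetry,
\begin{equation}\label{e.move}
W(\bn')=g(\bn,\bn')\,W(\bn).
\end{equation}

\smallskip\noindent\emph{Step 2: in cases {\rm(a)} and {\rm(b)}, the group $N^k$
preserves $W(\bn)$ for $\bn$ in $\FF_1$.}
Fix a coordinate $i$. Let $H(\bn)\subseteq G^k$ be the stabilizer of $W(\bn)$, and
$H_i(\bn)$ its intersection with the $i$th factor. These groups are small. The Lie
algebra of $H_i(\bn)$ is the fibre at $t=0$ of the closure of
$\{(t,z):t\ne0,\ 1+tz\in H_i(\bn)\}$, so it has height at most $D^Cq$. By
\eqref{e.move}, the matrix $M_{n_i,n_i'}$ conjugates $H_i(\bn)$ to $H_i(\bn')$.

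Apply Lemma~\ref{l.height} to these Lie algebras, on the $i$th side of the cube,
with $K=E^{2k}$. For large $\Theta$ it shows that they are $G$-stable. So the
identity component $H_i^0$ is normal in $G$, and independent of $\bn$.

Now take $\bn,\bn'$ in $\FF_1$ with $n_i$ least and $n_i'$ greatest. The set
$$
\mathcal T=\{g\in G^k:gW(\bn)=W(\bn')\}
$$
is a small left coset of $H=H(\bn)$, and contains $g(\bn,\bn')$. Let
$\Sigma^0\subseteq\A^1\times G^{k+1}$ consist of the points
$(x,u,u',(g_l)_{l\ne i})$ such that $B(x)$ is defined and, with $g_i=uB(x)u'$, we
have $g\in\mathcal T$. Its closure $\Sigma$ is small.

By Lemma~\ref{l.marked} there are $Q/E^C$ integers $m\in[n_i,n_i']$ that are
$Q$-marked. Their places $v(m)$ are distinct. Each gives a point
$$
\big(m,\ M_{m+\tau,n_i'},\ M_{n_i,m},\ (M_{n_l,n_l'})_{l\ne i}\big)\in\Sigma .
$$
With $O(1)$ exceptions this point is $v(m)$-integral. To see this, note that
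$A(n)$ is integral outside the disjoint blocks $[m',m'+\tau)$ with $m'$ congruent
to a singularity. The product over the block of an inessential singularity is
integral in $PGL(V)$. The only essential block in range starts at $m$, and it
misses the intervals with $l\ne i$ because the gaps are large. The exceptions are
the places for which a block contains one of the $2k$ endpoints. There are $O(1)$
of these, since $p_{v(m)}\ge X^{3/4}$.

If $\Sigma$ did not meet $\{x=\xi\}$, then $(x-\xi)\Psi=1$ on $\Sigma$ for a small
polynomial $\Psi$. It would be non-integral at each of these $Q/E^C$ places. This
is impossible, as its height is at most $D^CQ/E^\Theta$. So $\Sigma$ meets
$\{x=\xi\}$. Hence $\Sigma^0$ has a point over $\overline\Q((t))$ whose coordinates
are power series, with $x(0)=\xi$.

Translate the corresponding point of $\mathcal T$ into $H$ by a constant. Its
coordinates other than the $i$th are regular at $t=0$. The homomorphism
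$H/H_i^0\to G^{k-1}$ has finite kernel, so it is a finite morphism. Thus the point
is regular in $H/H_i^0$, and its $i$th coordinate is regular in $G/H_i^0$. It
follows that $B$ is regular at $\xi$ modulo $H_i^0$, that is, $N\subseteq H_i^0$.

\smallskip\noindent\emph{Step 3: subvarieties of codimension two.}
Some cube of side $q$ contains patterns of $\FF_1$ whose first coordinates take at
least $q/E^{C\Theta}$ values. Fix one of them, $\bn^*$, and put $w=w(\bn^*)$,
$W=W(\bn^*)$ and $r=\dim W$.

Let $(v,\bn)$ be any pattern of $\FF_1$ in this cube, and put
$\beta_i=b(n_i)M_{n_i^*,n_i}$. Let $\tilde W$ be the closure of the set of points
$$
(u,[y],[\beta_1u_1y],\ldots,[\beta_ku_ky])\in W\times\PP(V)\times(\PP^{e-1})^k .
$$
Here $y$ is arbitrary in case (a), and $y=y_{n_0}$ otherwise. So $\tilde W$ is
small, and $\dim\tilde W\le r+k-2$. Let $\tilde Y\subseteq\tilde W$ be the part
where the first coordinate vanishes in each of the $k$ last factors, and let $Y$
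be its projection to $W$. We want
\begin{equation}\label{e.codim}
\dim Y\le r-2,
\end{equation}
which for $r\le1$ means that $Y$ is empty.

In cases (a) and (b), the group $N^k$ acts on $\tilde W$ by Step~2. Its $i$th
factor acts on the $i$th copy of $\PP^{e-1}$, because $\ker\beta_i$ is $N$-stable.
(In case (a) the first factor also acts on $y$.) By \eqref{e.b} and the normality
of $N$, the $i$th hyperplane contains no orbit. Cut $\tilde W$ by the hyperplanes
one at a time. Before the $i$th cut, every component is invariant under the $i$th
factor $N$, so it is not contained in the $i$th hyperplane. Each cut lowers the
dimension, and \eqref{e.codim} follows.

In case (c), \eqref{e.W} shows that $u_2=M_{n_1^*,n_2^*}u_1$ on $W$. Identify $W$
with its first projection. Then
$$
M_{n_1^*,n_1}Y\subseteq M_{n_1^*,n_1}W\cap\mathcal Y^j_{n_1}.
$$
By Kleiman's theorem on general translates~\cite{Kl}, the pairs $(x,g)$ for which
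$gW\cap\mathcal Y_x^j$ is nonempty of dimension $>r-2$ are not dense. By
Proposition~\ref{p.elim} they lie on a hypersurface of degree at most $D^C$. For
small $\ep$, Lemma~\ref{l.zero} shows that this affects at most half of the values
of $n_1$. Discard those.

By \eqref{e.sparse}, the patterns satisfying \eqref{e.codim} involve at least
$q^{\theta_1}/E^{C\Theta}\ge E$ distinct places, if $\ep$ is small.

\smallskip\noindent\emph{Step 4: the auxiliary polynomial.}
Choose $r$ coordinates $z=(z_1,\ldots,z_r)$ that are algebraically independent on
$W$. For each of these places $v$ take one pattern. By \eqref{e.codim} there are
coprime small polynomials $\Phi_v,\Phi_v'\in F[z]$ vanishing on its set $Y$. If
$Y$ is empty, take both equal to $1$.

The variety $\tilde W$ contains a point $(w,[y],[b_{n_1}],\ldots,[b_{n_k}])$. Use
charts in which its projective coordinates are $v$-integral. The $k$ coordinates
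that define $\tilde Y$ then have absolute value at most $e^{-\la}$. By
\eqref{e.w}, for small $\ep$,
$$
D^C\big(q+\log\|w\|_v\big)\le\la/E .
$$
Apply Proposition~\ref{p.elim}(ii) to the equations of $\tilde W$ together with
these $k$ coordinates. We get $D_*=D^C\ge\Lambda^2$ such that $\Phi_v$ and
$\Phi_v'$ have degree at most $D_*$, and
$$
|\Phi_v(w)|_v,\ |\Phi'_v(w)|_v\le e^{-\la/D_*}.
$$

Take $s=\lceil D_*^7\rceil$ of the places. Let $r\ge2$. Among the $\binom{t+r}{r}$-dimensional
space of polynomials of degree at most $t$, consider the sums
$\Psi\Phi_v+\Psi'\Phi_v'$ in which both terms have degree at most $t$. They form a
subspace of codimension at most $D_*^2\binom{t+r-2}{r-2}$, by the Hilbert function
of a complete intersection. For $t=\lceil r\sqrt s\,D_*\rceil$, some $\Phi\ne0$
therefore lies in all $s$ subspaces. By Cramer's rule, $\Phi$ and all the
cofactors can be taken small. If $r\le1$, take $\Phi=1$.

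Now $|\Phi(w)|_v\le e^{-\la/2D_*}$ at each of the $s$ places. Since $\Phi$ does
not vanish on $W$, we have $\Phi(w)\ne0$ by \eqref{e.W}. The product formula gives
$$
\frac{s\la}{2D_*}\le h(\Phi(w))\ll\sqrt s\,D_*\,\la\Lambda^2 .
$$
Thus $\sqrt s\ll D_*^3$, a contradiction.
\end{proof}

\begin{theorem}\label{t.sing}
Let $(a_n)$ be an integer sequence with a reduced presentation that has an
essential singularity. There is $c>0$ such that, for all large $X$ and every set
$S$ of at most $cX$ primes, at least $cX$ of the terms $a_n$ with $X\le n\le2X$
are nonzero and have a prime factor outside $S$. In particular, for some $c'>0$,
$$
P^+(a_n)>c'n\log n
$$
on a set of integers of positive lower density.
\end{theorem}

\begin{proof}
Suppose that $S$ violates the first assertion. Let $S'$ consist of the infinite
places and the places above $S$. Let $\mathcal N$ be the set of $n\in\GG$ for
which the lower bound of Lemma~\ref{l.weights}(i) holds and all prime factors of
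$a_n$ lie in $S$. We intersect all the sets $T_v$ with $\mathcal N$.

Put $k_0=j_0+2$. For each $v\in S'$ set aside the $k_0$ elements of $\mathcal N$
of largest weight $\la_v$. If $c$ is small, $\gg X$ elements remain. By
Lemma~\ref{l.weights} their total weight at $S'$ is at least $X^2/\LL^C$. A
nonzero weight at a finite place is $\gg1$. Sorting the weights into dyadic
ranges, we find $1\ll\la\ll X\LL$ with
\begin{equation}\label{e.inc}
\sum_{v\in S',\ |T_v|\ge k_0}|T_v|\ \ge\ \frac{X^2}{\la\LL^C}.
\end{equation}

Cut $[X,2X]$ into intervals of length about $H=X^{1/(2d+2)}$. By
Corollary~\ref{c.indep} and Lemma~\ref{l.weights}(iii), in each interval only
$O(H^{d+1}\LL)$ of the sets $T_v$ have more than $H^{1-\theta_1}$ elements. So the
sum in \eqref{e.inc} is $O(X^2H^{-\theta_1}+X^{3/2}\LL)$. Together with
\eqref{e.sparse}, this gives a constant $\theta\in(0,1)$ such that
$$
\la\ge X^\theta,\qquad|T_v|\le X^{1-2\theta}\quad\text{for all }v .
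$$
The infinite places and those with $p_v<X^\theta$ contribute $O(X^{1-\theta})$ to
\eqref{e.inc}, and we drop them.

Take $\ep$ from Lemma~\ref{l.main}, and put $\delta=\ep^2\theta/6$. An integer
lies in $O(X\LL/\la)$ of the sets $T_v$. So it suffices to find a family as in
(a), (b) or (c) with at least $X^2\LL^2/\la\Lambda$ patterns, those with the same
place being disjoint.

\smallskip
Suppose first that $\la\le X^{1-3\delta}$. Put $Q_0=\la X^{2\delta}$ and
$Q_{i+1}=Q_i^{1-\ep}$; then $Q_1\le\la$. From each $T_v$ remove, for as long as
possible, $(d+1)$-tuples of diameter at most $Q_i$ with gaps at least $Q_{i+1}$.
Here $i$ may be any of the boundedly many indices with $Q_i\ge X^\delta$.

What is left of $T_v$ in an interval of length $Q_i$ is covered by $d$ intervals
of length $Q_{i+1}$. So $O(X^\delta)$ elements are left in each interval of length
$Q_0$, and $O(X^{2-\delta}/\la)$ in all the sets $T_v$ together. By \eqref{e.inc},
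some index $i$ was used $X^2/\la\LL^C$ times. This is case (a), with $Q=Q_i$.

\smallskip
Suppose next that $\la>X^{1-3\delta}$. Split each $T_v$ into groups of $k_0$
consecutive elements, and pair the first and last of each group. All gaps exceed
$j_0$. For some $Q\le\ep_0X$, at least $X^2/\la\LL^C$ pairs have their gap in
$(Q/2,Q]$. If $Q^\ep\ge X^{3\delta}$, this is case (b). Otherwise
$Q\le X^{\ep/2}$. Keeping only the most frequent gap, we get case (c), with
$\ep_0X$ in place of $Q$.

\smallskip
Every case contradicts Lemma~\ref{l.main}. For the last assertion, let $S$ consist
of the first $\lfloor cX\rfloor$ primes.
\end{proof}

\begin{corollary}\label{c.fact}
For every nonzero $f\in\Z[x]$ there is $c>0$ such that
$P^+(n!+f(n))>cn\log n$ on a set of positive lower density. In particular,
$$
\limsup_{n\to\infty}\frac{P^+(n!+1)}{n}=\infty .
$$
\end{corollary}

\begin{proof}
Take $G=\{\operatorname{diag}(t,1)\}$, $A=\operatorname{diag}(x+1,1)$, $\ell=(1,f)$
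and $y_n=(n!,1)^{T}$. Conditions (R2) and (R3) are clear. Suppose $\sigma^j$
preserves a horizontal curve $t^m+\cdots+r(x)=0$. Then
$r(x+j)/r(x)=\big((x+1)\cdots(x+j)\big)^m$, which is impossible by degrees. So
(R1) holds. The singularity $-1$ is essential.
\end{proof}

\section{Recurrences without Essential Singularities}\label{sec:nonsing}

Here the growth condition reduces the problem to constant coefficients. We write
$S_0$ for a sufficiently large fixed finite set of places, containing the infinite
ones.

\begin{lemma}\label{l.G}
Let $(a_n)$ be an integer sequence with $|a_n|\le C^n$, with a reduced
presentation that has no essential singularity. Then $a_n=\gamma_nu_n$, where
$u_n=\sum_if_i(n)\rho_i^n$ for some polynomials $f_i$, and $\gamma_n$ is
hypergeometric with
\begin{equation}\label{e.gamma}
\sum_{v\notin S_0}\log\max(1,|\gamma_n|_v)\ll\log n .
\end{equation}
\end{lemma}

\begin{proof}
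By Lemma~\ref{l.gauge}, $y_n=\gamma_nS(n)\tilde y_n$, with
$\gamma_{n+1}=r(n)\gamma_n$ and $\tilde y_{n+1}=\tilde A(n)\tilde y_n$. We may
assume that $\ell S$ is polynomial. Outside $S_0$ we have $\|\tilde y_n\|_v=1$. By
Corollary~\ref{c.indep}, the vector $\gamma_n\tilde y_n$ is obtained from the
integers $a_n,\ldots,a_{n+C}$ by a fixed rational matrix. This gives
\eqref{e.gamma}.

At a finite place of $S_0$ we have $\log|\gamma_n|_v=O(n)$. Every complex
conjugate of $\gamma_n$ has modulus $n!^{\deg r}e^{O(n)}$. So the product formula
gives $\deg r\ge0$, and all conjugates of $\tilde y_n$ grow at most exponentially.
Thus the entries of $Y(z)=\sum_{n\ge n_0}\tilde y_nz^n$ are $G$-functions. By the
theorems of Chudnovsky and Katz~\cite{An}, they satisfy differential equations
with only regular singular points.

Now $Y-z\tilde A(z\frac{d}{dz})Y$ is a polynomial. The difference $Y_1$ of two
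branches of $Y$ therefore satisfies $Y_1=z\tilde A(z\frac{d}{dz})Y_1$. Near $0$ it
is a series of terms $z^\alpha\log^jz$, and comparing the lowest exponents gives
$Y_1=0$. So $Y$ is single-valued with regular singularities, hence rational. Take
$u_n=\ell(n)S(n)\tilde y_n$.
\end{proof}

We use the following theorem of Evertse~\cite{Ev}, stated here for large
solutions only.

\begin{proposition}\label{p.sub}{\rm (Quantitative Subspace Theorem)}
Let $S$ be a finite set of places containing the infinite ones, and let
$0<\delta<1$. For $v\in S$ let $L_{1v},\ldots,L_{mv}$ be independent linear forms
over $F$ in $m\ge2$ variables, of height at most $\eta$. There is $t$, depending
only on $m$, $\delta$ and $|S|$, such that the solutions $z\in F^m$ of
$$
\prod_{v\in S}\prod_{i=1}^m\frac{|L_{iv}(z)|_v}{\|z\|_v}
\le e^{-(m+\delta)h([z])}\prod_{v\in S}|\det(L_{1v},\ldots,L_{mv})|_v
$$
with $h([z])\ge\eta+t$ lie in at most $t$ proper subspaces.
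\end{proposition}

\begin{lemma}\label{l.sub}
Given $m$ and $C_0\ge1$, there is $K$ for which the following is impossible. We
have a place $v\notin S_0$, a linear form $L$ in $m$ variables, and numbers
$\la_1,\ldots,\la_K$ with $\la_1\ge K(1+h(L))$ and $\la_{j+1}\ge K\la_j$. For each
$\la=\la_j$ there is a vector $z$ of nonzero $S_0$-integers with
$$
h(z)\le C_0\la,\qquad\sum_i\sum_{v'\in S_0}\log|z_i|_{v'}\le\la/K,\qquad
0<|L(z)|_v\le e^{-\la}.
$$
\end{lemma}

\begin{proof}
The hypotheses give $|z_i|_v\ge e^{-\la/K}$. So the nonzero number $L(z)/z_1$ has
height at least $\la-\la/K$, and $h([z])\ge\la/2$ for large $K$. This settles
$m=1$. We continue by induction.

We may assume that $z_1$ occurs in $L$. Apply Proposition~\ref{p.sub} with the
coordinates as forms at $S_0$, with $L,z_2,\ldots,z_m$ at $v$, and with
$\delta=1/2C_0$. The left side is at most $e^{-\la+\la/K-mh([z])}$, so all $K$
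vectors are solutions. Hence $K/t$ of them lie in one proper subspace.

List these by increasing $\la$. The span of the initial segments stays constant
along a run of at least $K/tm$ vectors. If the run starts at $\la_j$, its members
satisfy a nontrivial linear relation of height $O(\la_j)$. Use the relation to
eliminate one variable from $L$. For large $K$, the later members of the run
contradict the case $m-1$.
\end{proof}

\begin{lemma}\label{l.lrs}
Let $a_n=\gamma_nu_n$ be integers, where $\gamma_n\ne0$ satisfies \eqref{e.gamma}
and $u_n=\sum_{i=1}^sf_i(n)\rho_i^n$. Suppose that $s\ge2$, that all $f_i$ and
$\rho_i$ are nonzero, and that no ratio of two of the $\rho_i$ is a root of unity.
Then $P^+(a_n)/n$ is unbounded.
\end{lemma}

\begin{proof}
Let $d=\sum_i(1+\deg f_i)$. By Schmidt's theorem~\cite{Sc} there is $k$ such that
no nontrivial combination of the $d$ sequences $n^j\rho_i^n$, $j\le\deg f_i$, has
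$k$ zeros. In particular $u_n\ne0$ for large $n$. For $n\in[X,2X]$ we now put
$$
\la_v(n)=\log\big(\max_i|\rho_i|_v^n/|u_n|_v\big),\qquad
T_v(\la)=\{n:\la_v(n)\ge\la\}.
$$
Then $\la_v(n)\ll X$, and $\sum_v\la_v(n)=n\,h([\rho_1:\cdots:\rho_s])\gg X$. By
\eqref{e.gamma}, the places outside $S_0$ that do not divide $a_n$ contribute
$O(\LL)$. If $P^+(a_n)=O(n)$, there is therefore a set $S$ of $O(X/\LL)$ places
with
\begin{equation}\label{e.lrs}
\sum_{v\in S}\ \sum_{\la=1,2,4,\ldots}\la\,|T_v(\la)|\gg X^2 .
\end{equation}

Any $k$ elements of $T_v(\la)$ in an interval of length $H$ include
$n_1,\ldots,n_d$ with
$$
\Delta=\det\big((n_l-n_1)^j\rho_i^{\,n_l-n_1}\big)\ne0 .
$$
Expand $u_{n_1+t}$ in the sequences $t^j\rho_i^t$. The coefficient with
$j=\deg f_i$ is a nonzero constant times $\rho_i^{n_1}$. Cramer's rule gives
$\la\ll H$ for every $v$, and $|\Delta|_v\le e^{-\la}$ for $v\notin S_0$. By the
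first bound, every term $\la|T_v(\la)|$ is $O(X)$.

Fix $\ep>0$ and $v\notin S_0$. If $|T_v(\la)|\ge\ep X/\la+k$, we can take
$H\le k\la/\ep$. Then $\Delta$ is a sum of at most $d!$ nonzero terms. Each is an
integer of size $H^{O(1)}$ times an $S_0$-unit of height $O(H)$. By
Lemma~\ref{l.sub}, this happens for only $O_\ep(1)$ dyadic values of $\la$,
uniformly in $v$. So the inner sum in \eqref{e.lrs} is $O(\ep X\LL)+O_\ep(X)$ for
$v\notin S_0$, and $O(X\LL)$ for $v\in S_0$. For small $\ep$ this contradicts
\eqref{e.lrs}.
\end{proof}

\begin{theorem}\label{t.main}
Let $(a_n)$ be a P-recursive sequence of integers with $|a_n|\le C^n$. Then
$P^+(a_n)=O(n)$ if and only if $(a_n)$ has a product formula.
\end{theorem}

\begin{proof}
A product formula clearly gives the bound. Conversely, suppose $P^+(a_n)=O(n)$.
We may pass to sections and ignore those that are zero. By
Proposition~\ref{p.galois} we may assume that there is a reduced presentation. By
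Theorem~\ref{t.sing} it has no essential singularity, so Lemma~\ref{l.G} applies.
After passing to sections again, no ratio of two of the $\rho_i$ is a root of
unity. By Lemma~\ref{l.lrs} there is only one $\rho_i$, and $(a_n)$ is
hypergeometric.

The ratio $a_{n+1}/a_n$ takes rational values, so it lies in $\Q(n)$. Let
$f\in\Z[x]$ be an irreducible factor of its numerator or denominator. Apart from
finitely many primes, every prime factor of $f(n)$ divides $a_na_{n+1}$. Hence
$P^+(f(n))=O(n)$. By Nagell's theorem~\cite{Na}, this forces $f$ to be linear.
\end{proof}

\begin{corollary}
The ratio $P^+(a_n)/n$ is unbounded for the Ap\'ery numbers, the central Delannoy
numbers and the Schr\"oder numbers.
\end{corollary}

Indeed, their growth rates are positive powers of $1+\sqrt2$, whereas the growth
rate of a product formula has a rational power.

\section{Shapes with a Fixed Number of Rows}\label{sec:syt}

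A \emph{linear family of shapes} is a sequence of diagrams $D_n$ with a fixed
number $m$ of rows, where row $i$ occupies the columns from $\alpha_i(n)$ to
$\beta_i(n)$. Here $\alpha_i$ and $\beta_i$ are integer polynomials of degree at
most one. An SYT is a labeling of the cells by $1,\ldots,|D_n|$ that increases
from each cell to its right and lower neighbours. Their number is $f^{D_n}$.
Ordinary, skew, shifted and truncated shapes are all of this kind. The truncation
may grow with $n$, and may occur on both sides.

\begin{lemma}\label{l.syt}
For every linear family, $f^{D_n}$ is P-recursive and $f^{D_n}\le m^{|D_n|}$.
\end{lemma}

\begin{proof}
A tableau is determined by the row of each entry, which gives the bound.

For the rest we use the pivoting of~\cite{AKR}, with the first and last cell of
every row as pivots. Fix the order in which the pivots are filled, and the number
of cells of each row filled before each pivot. The admissible data are described
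by a Boolean combination of linear inequalities in these numbers and $n$.

The cells filled strictly between two consecutive pivots form a set $\zeta$ which
is convex in the order of the diagram. Suppose that rows $i$ and $i+1$ of $\zeta$
share a column, and that row $i$ ends in column $j$. The cell $(i,j+1)$ lies in
$D_n$, since $(i,j)$ is not a pivot. By convexity, row $i+1$ of $\zeta$ ends in a
column at most $j$. The symmetric statement holds for the left ends. So each
connected component of $\zeta$ is an ordinary skew shape.

By Aitken's determinant~\cite{Ai}, the number of fillings of $\zeta$ is a signed
sum of multinomial coefficients, with arguments linear in the data. Hence
$f^{D_n}$ is a finite signed combination of sums of products of multinomial
coefficients. Each sum runs over the lattice points of a polytope whose
inequalities are linear in $n$. Multinomial coefficients, and the lattice points
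of a rational polyhedron, have rational generating functions. The closure of
D-finite series under Hadamard products and summation~\cite{Li} completes the
proof.
\end{proof}

\begin{theorem}\label{t.syt}
Let $(D_n)$ be a linear family of shapes. Then either $f^{D_n}$ has a product
formula, or
$$
\limsup_{n\to\infty}\frac{P^+(f^{D_n})}{|D_n|}=\infty .
$$
In particular, if $f^{D_n}$ has no prime factor larger than $|D_n|$ for all large
$n$, then it has a product formula.
\end{theorem}

\begin{proof}
Combine Lemma~\ref{l.syt} with Theorem~\ref{t.main}, noting that $|D_n|=O(n)$.
\end{proof}

\section{Final Remarks and Open Problems}\label{sec:final}

For linear families, Theorem~\ref{t.syt} shows that the formulas requested
in~\cite{AKR} always exist. It does not list the families that have them. It also
says nothing about shapes that grow in both directions, such as truncated squares
and staircases, whose numbers of SYT grow too fast to be P-recursive.

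\begin{question}
Let $\kappa$ be a fixed partition. Suppose that $f^{(n^n)\setminus\kappa}$ has no
prime factor larger than the size, for all large $n$. Must the ratio
$f^{(n^n)\setminus\kappa}/f^{(n^n)}$ have a product formula?
\end{question}

The growth condition in Theorem~\ref{t.main} was used only in Lemma~\ref{l.G}.
Without it, the one case left open is that of systems in $GL_d(F[x])$ with
solutions of factorial growth. An example is $a_{n+1}=na_n+a_{n-1}$.

\begin{conjecture}
Theorem~\ref{t.main} holds for all P-recursive integer sequences.
\end{conjecture}

\begin{thebibliography}{99}

\bibitem{AKR} R.\ M.\ Adin, R.\ C.\ King and Y.\ Roichman, {\em Enumeration of
standard Young tableaux of certain truncated shapes}, Electron.\ J.\ Combin.\
{\bf 18}(2) (2011), P20.

\bibitem{Ai} A.\ C.\ Aitken, {\em The monomial expansion of determinantal
symmetric functions}, Proc.\ Royal Soc.\ Edinburgh (A) {\bf 61} (1943), 300--310.

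\bibitem{An} Y.\ Andr\'e, $G$-Functions and Geometry, Vieweg, 1989.

\bibitem{BPR} S.\ Basu, R.\ Pollack and M.-F.\ Roy, Algorithms in Real Algebraic
Geometry, second ed., Springer, 2006.

\bibitem{BBY} J.\ P.\ Bell, S.\ N.\ Burris and K.\ Yeats, {\em On the set of zero
coefficients of a function satisfying a linear differential equation}, Math.\
Proc.\ Cambridge Philos.\ Soc.\ {\bf 153} (2012).

\bibitem{Be} J.-P.\ B\'ezivin, {\em Sur un th\'eor\`eme de G.\ P\'olya}, J.\ Reine
Angew.\ Math.\ {\bf 364} (1986).

\bibitem{BP} E.\ Bombieri and J.\ Pila, {\em The number of integral points on arcs
and ovals}, Duke Math.\ J.\ {\bf 59} (1989).

\bibitem{BGS} J.-B.\ Bost, H.\ Gillet and C.\ Soul\'e, {\em Heights of projective
varieties and positive Green forms}, J.\ Amer.\ Math.\ Soc.\ {\bf 7} (1994).

\bibitem{ES} P.\ Erd\H os and C.\ L.\ Stewart, {\em On the greatest and least
prime factors of $n!+1$}, J.\ London Math.\ Soc.\ (2) {\bf 13} (1976).

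\bibitem{Ev} J.-H.\ Evertse, {\em An improvement of the quantitative subspace
theorem}, Compositio Math.\ {\bf 101} (1996), 225--311.

\bibitem{HB} D.\ R.\ Heath-Brown, {\em The density of rational points on curves
and surfaces}, Ann.\ of Math.\ {\bf 155} (2002).

\bibitem{He} J.\ Heintz, {\em Definability and fast quantifier elimination in
algebraically closed fields}, Theoret.\ Comput.\ Sci.\ {\bf 24} (1983).

\bibitem{vH} M.\ van Hoeij, {\em Finite singularities and hypergeometric solutions
of linear recurrence equations}, J.\ Pure Appl.\ Algebra {\bf 139} (1999).

\bibitem{Kl} S.\ L.\ Kleiman, {\em The transversality of a general translate},
Compositio Math.\ {\bf 28} (1974).

\bibitem{KPS} T.\ Krick, L.\ M.\ Pardo and M.\ Sombra, {\em Sharp estimates for
the arithmetic Nullstellensatz}, Duke Math.\ J.\ {\bf 109} (2001).

\bibitem{La} L.\ Lai, {\em On the largest prime divisor of $n!+1$},
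arXiv:2103.14894.

\bibitem{Li} L.\ Lipshitz, {\em D-finite power series}, J.\ Algebra {\bf 122}
(1989).

\bibitem{Lu} F.\ Luca, {\em Prime divisors of binary holonomic sequences}, Adv.\
in Appl.\ Math.\ {\bf 40} (2008).

\bibitem{LS} F.\ Luca and I.\ E.\ Shparlinski, {\em Prime divisors of shifted
factorials}, Bull.\ London Math.\ Soc.\ {\bf 37} (2005).

\bibitem{MW} M.\ R.\ Murty and S.\ Wong, {\em The $ABC$ conjecture and prime
divisors of the Lucas and Lehmer sequences}, in: Number Theory for the Millennium
III, A K Peters, 2002.

\bibitem{Na} T.\ Nagell, {\em G\'en\'eralisation d'un th\'eor\`eme de
Tchebycheff}, J.\ Math.\ Pures Appl.\ (8) {\bf 4} (1921).

\bibitem{Pa} G.\ Panova, {\em Tableaux and plane partitions of truncated shapes},
Adv.\ in Appl.\ Math.\ {\bf 49} (2012).

\bibitem{PZ} A.\ Perelli and U.\ Zannier, {\em On recurrent mod $p$ sequences},
J.\ Reine Angew.\ Math.\ {\bf 348} (1984).

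\bibitem{Po} G.\ P\'olya, {\em Arithmetische Eigenschaften der Reihenentwicklungen
rationaler Funktionen}, J.\ Reine Angew.\ Math.\ {\bf 151} (1921).

\bibitem{Pr} K.\ Prachar, Primzahlverteilung, Springer, 1957.

\bibitem{PS} M.\ van der Put and M.\ F.\ Singer, Galois Theory of Difference
Equations, Lecture Notes in Math.\ 1666, Springer, 1997.

\bibitem{Sc} W.\ M.\ Schmidt, {\em The zero multiplicity of linear recurrence
sequences}, Acta Math.\ {\bf 182} (1999).

\bibitem{Sh} I.\ E.\ Shparlinski, {\em Number of different prime divisors of
recurrence sequences}, Math.\ Notes {\bf 42} (1987), 773--780.

\bibitem{St1} C.\ L.\ Stewart, {\em On the greatest and least prime factors of
$n!+1$, II}, Publ.\ Math.\ Debrecen {\bf 65} (2004).

\bibitem{St2} C.\ L.\ Stewart, {\em On prime factors of terms of binary recurrence
sequences}, Acta Arith.\ {\bf 209} (2023).

\end{thebibliography}
\end{document}
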